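# Lower tail of KPZ growth and the Gaussian free field

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study a class of non-integrable lattice growth models of KPZ type, in every dimension $d\ge1$, conditioned to grow more slowly than they typically do. We prove that the conditioned interface has a local limit, and that the space-time fluctuations of this limit converge to the $(d+1)$-dimensional Gaussian free field. This holds at every depth in the lower tail, with no small parameter. For $d=1$ it gives the logarithmic roughness and conformal invariance predicted for driven systems at high current.

## 1. Introduction

The Kardar–Parisi–Zhang (KPZ) equation
$$\partial_t h=\tfrac12\Delta h+\tfrac12|\nabla h|^2+\xi$$
describes an interface growing under a random force $\xi$ [KPZ]. Such an interface can be made too high by changing the noise along one path. To keep it too low, the noise must change throughout a region of space-time. For $d=1$, Corwin and Ghosal [CG] proved the first tight bounds on this lower tail: a deviation of order $T$ at time $T$ costs $e^{-\Theta(T^2)}$. The rate function was then found in [Ts, CC]. Related results hold for TASEP [OT] and the stochastic six-vertex model [DLM]. All of these use exact solvability or a comparison with a solvable model.

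This paper asks how the interface fluctuates when the lower tail event occurs. The physics literature predicts that it leaves the KPZ class. A driven system conditioned on a high current should have dynamic exponent $1$, be hyperuniform, and be described by a conformally invariant free field [Sp, PSS, JTS, KS]. These predictions come from free fermions, the Bethe ansatz and fluctuating hydrodynamics.

Conditional fluctuations have been studied rigorously in the upper tail, where Brownian bridges appear [LW, GHZ]. Free field limits are known for determinantal models [Ke, DFZ], weakly interacting dimers [GMT], the six-vertex model with $-1\le\Delta\le-\frac12$ [DKLM], and convex gradient models [NS, GOS]. We know of no earlier proof of the prediction for a growth model without determinantal structure.

Let $D=d+1$. Write $z=(x,t)\in\mathbb Z^D$, let $e_0$ be the unit time step, and let $\mathcal E=\{\pm e_1,\dots,\pm e_d\}$. Set
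$$\nabla_eh(z)=h(z+e)-h(z),\qquad \nabla'h=(\nabla_eh)_{e\in\mathcal E},\qquad \nabla h=(\nabla_{e_0}h,\nabla'h).$$
We consider the growth model
$$\nabla_{e_0}h(z)=H(\nabla'h(z))+\omega(z),\qquad h(\cdot,0)=0,\tag{1.1}$$
where the $\omega(z)$ are independent standard Gaussians. We assume that $H\in C^2(\mathbb R^{2d})$ and that, for some $\kappa>1$ and $\beta<2$,
$$\partial_eH\ge\kappa^{-1},\qquad 1-\sum_{e\in\mathcal E}\partial_eH\ge\kappa^{-1},\qquad \kappa^{-1}(1+|u|)^{-\beta}\le D^2H(u)\le\kappa .\tag{1.2}$$
Thus (1.1) is a monotone discretization of the KPZ equation whose nonlinearity grows linearly at large slopes. See [Ch, AC] for models of this kind. An example is $H(u)=\frac1{4d}\sum_eu_e+\theta(\langle u\rangle-\langle u\rangle^{1/2})$, with $\langle u\rangle=\sqrt{1+|u|^2}$ and $\theta>0$ small. The typical velocity on $\mathbb Z^d$ is $v_0=\lim_t\mathbb Eh(0,t)/t$.

We run (1.1) up to time $T$ on the torus $(\mathbb Z/L\mathbb Z)^d$ with $L=2T+1$. Each $h(x,T)$ then has the same law as on $\mathbb Z^d$. Put
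$$\Gamma=(\mathbb Z/L\mathbb Z)^d\times\{0,\dots,T-1\},\qquad V=|\Gamma|,\qquad Y=\sum_xh(x,T).$$
For $f\in C_c^\infty(\mathbb R^D;\mathbb R^D)$ and a random field $h$, define
$$F_\ell=\ell^{-D/2}\sum_z\sum_{i=0}^df_i(z/\ell)\big(\nabla_{e_i}h(z)-\mathbb E\nabla_{e_i}h(z)\big).$$

**Theorem 1.1.** *Assume (1.2) and fix any $v<v_0$.*

(a) *As $T\to\infty$, $V^{-1}\log\mathbb P(Y\le vV)$ converges to a strictly negative limit. Condition on $\{Y\le vV\}$ and let $z_T$ be uniform in $\Gamma$. Then $h(z_T+\cdot)-h(z_T)$ converges in law to a field $\mathsf h$ on $\mathbb Z^D$ with stationary ergodic increments and velocity $v$.*

(b) *There is a positive definite matrix $a=a(v)$ such that, for every $f$, the statistic $F_\ell$ of $\mathsf h$ converges as $\ell\to\infty$, in law and with all moments, to a centered Gaussian with variance*
$$\sigma_f^2=\int_{\mathbb R^D}\frac{|k\cdot\hat f(k)|^2}{k\cdot ak}\,\frac{dk}{(2\pi)^D}=\sup_{\varphi\in C_c^\infty}\Big\{2\int f\cdot\nabla\varphi-\int\nabla\varphi\cdot a\nabla\varphi\Big\}.\tag{1.3}$$

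(c) *For $|z|\ge2$, $\operatorname{Var}(\mathsf h(z)-\mathsf h(0))$ is comparable to $\log|z|$ if $d=1$, and is bounded if $d\ge2$.*

Since $F_\ell$ is linear in $f$, part (b) says that $\ell^{(d-1)/2}(\mathsf h-\mathbb E\mathsf h)(\ell\,\cdot)$ converges, modulo constants, to the Gaussian free field with covariance $(-\nabla\cdot a\nabla)^{-1}$. Space and time are scaled equally. For $d=1$ the conditioning has probability $e^{-\Theta(T^2)}$, which is the regime of [CG].

The proof has three steps.

**Step 1.** We replace the conditioning by the tilt $e^{-\lambda Y}$. The tilted measure is log-concave in the noise, which gives moment bounds. It is also the law of a controlled growth process, which gives a unique local limit.

**Step 2.** In the height variables the tilted measure is a Markov field. Integration by parts and conditioning outside small cubes define $a$. They also produce approximate solutions of Stein's equation. This reduces (b) to the bound $\limsup\operatorname{Var}F_\ell\le\sigma_f^2$.

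**Step 3.** We deduce that bound from a sharp entropy inequality, which is the main part of the proof. A causal coupling writes relative entropy as a sum of nonnegative local costs. We bound these costs from below cube by cube.

The rest of the introduction states the results behind these steps. Constants $c,C$ never depend on $T$ or $\ell$.

### 1.1. The tilted measure and its local limit

For $\lambda>0$, let $\mu=\mu_{T,\lambda}$ have density proportional to $e^{-\lambda Y}$ with respect to $\mathbb P$. For $z=(x,t)$ define
$$\rho(z)=\lambda\frac{\partial Y}{\partial\omega(z)},\qquad\bar\rho(z)=\mathbb E_\mu[\rho(z)\mid h(\cdot,s),\,s\le t].$$

**Proposition 1.2.** *Let $p<\infty$, and let $\lambda$ range over a compact subset of $(0,\infty)$. Under $\mu$, for all $z\in\Gamma$ and all deterministic vectors $b(z)$,*
$$\|\rho(z)\|_p+\|1/\rho(z)\|_p+\|\nabla h(z)\|_p\le C,\tag{1.4}$$
$$\Big\|\sum_zb(z)\cdot(\nabla h(z)-\mathbb E\nabla h(z))\Big\|_p\le C\Big(\sum_z|b(z)|^2\Big)^{1/2}.\tag{1.5}$$

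By Jensen's inequality, $\bar\rho$ obeys the same bounds as $\rho$.

**Theorem 1.3.** *Under $\mu_{T,\lambda}$, the field $(\nabla h,\bar\rho)$ seen from a uniform point converges in law to a stationary mixing field $(\nabla\mathsf h,\bar\rho)$. The same convergence holds from suitable deterministic points $y_T$. The velocity $v(\lambda)=\mathbb E\nabla_{e_0}\mathsf h$ is a decreasing homeomorphism from $(0,\infty)$ onto $(-\infty,v_0)$. Theorem 1.1(a) holds for $v=v(\lambda)$ with this field $\mathsf h$.*

### 1.2. Scores and the effective stiffness

For a deterministic function $\psi$, put
$$\mathcal D\psi=\nabla_{e_0}\psi-DH(\nabla'h)\cdot\nabla'\psi,\qquad q_\psi=(\mathcal D\psi)^2+\bar\rho\,D^2H(\nabla'h)[\nabla'\psi,\nabla'\psi].$$
Suppose $\psi$ is finitely supported, away from the times $0$ and $T$. Its *score* is $S_\psi=\sum_z\omega(z)\mathcal D\psi(z)$. Writing $\partial_\psi$ for the derivative in $h$ in the direction $\psi$, we show in Section 4.1 that
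$$\mathbb E[G\,S_\psi]=\mathbb E[\partial_\psi G],\qquad\mathbb ES_\psi^2=\sum_z\mathbb Eq_\psi(z).\tag{1.6}$$

For $\zeta\in\mathbb R^D$, write $q_\zeta$ for $q_\psi$ with $\psi(z)=\zeta\cdot z$. For a cube $Q$, let $\mathcal G_Q$ be generated by the height differences between points outside $Q$. Define
$$g_Q(\zeta)=S_\psi-\mathbb E[S_\psi\mid\mathcal G_Q],$$
where $\psi(z)=\zeta\cdot z$ within distance $2$ of $Q$. The values of $\psi$ elsewhere do not matter.

**Proposition 1.4.** *There is a positive definite matrix $a$ for which the field $\mathsf h$ has the following properties.*

(i) *As the cube $Q$ grows, $|Q|^{-1}\big(\sum_{z\in Q}q_\zeta(z)-\mathbb E[g_Q(\zeta)^2\mid\mathcal G_Q]\big)\to\zeta\cdot a\zeta$ in $L^1$.*

(ii) *For each $\varphi\in C_c^\infty(\mathbb R^D)$ and $\eta>0$, there are random variables $M_\ell$ such that $\limsup\mathbb EM_\ell^2\le\int\nabla\varphi\cdot a\nabla\varphi+\eta$ and*
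$$\mathbb E[M_\ell\,G(F_\ell)]-\Big(\int f\cdot\nabla\varphi\Big)\mathbb EG'(F_\ell)\to0$$
*for every $f$ and every $G$ with $G'$ and $G''$ bounded.*

### 1.3. An entropy inequality

**Theorem 1.5.** *Let $T=T(\ell)$ grow sufficiently fast, take $y_T$ as the origin, and center $F_\ell$ under $\mu$. For any probability measures $\nu_\ell\le2\mu$,*
$$\limsup_{\ell\to\infty}\,(\mathbb E_{\nu_\ell}F_\ell)^2\le2\sigma_f^2\,\limsup_{\ell\to\infty}\operatorname{Ent}(\nu_\ell\mid\mu).$$

### Outline

Section 2 discusses related problems. Section 3 derives Theorem 1.1 from the four results above. Section 4 proves Propositions 1.2 and 1.4 and Theorem 1.3. Section 5 proves Theorem 1.5.

## 2. Connections and extensions

### 2.1. Conformal invariance and hyperuniformity

For $d=1$, a linear change of coordinates turns the limit into a multiple of the standard planar free field. This is the conformal invariance predicted in [KS]. The slope $\nabla_{e_1}\mathsf h$ plays the role of a particle density. By Theorem 1.1(c), its sum over an interval of length $r$ has variance of order $\log r$. This is the hyperuniformity predicted in [JTS].

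### 2.2. Non-convex gradient models

In the height variables, $\mu$ is a gradient Gibbs measure whose Hamiltonian is not convex; see (4.7). The method of [NS, GOS] therefore does not apply. Earlier work on non-convex gradient models treats perturbative regimes [CD, AKM] or Gaussian mixtures [BS]. We use convexity in the noise variables together with locality in the height variables.

### 2.3. Sources of the method

The causal coupling is Föllmer's [Fö], and underlies the variational formula of [BD]. The uniqueness argument in Section 4.4 is the monotonicity argument of Lasry and Lions [LL], localized in the spirit of [FS]. Subtracting local terms from a score resembles Varadhan's non-gradient method [Va]. The cube-by-cube lower bound follows subadditive homogenization [DM].

### 2.4. Polymers and the continuum equation

Our theorem does not cover directed polymers or the continuum KPZ equation. They have the same convexity, but their linearized dynamics are not uniformly elliptic, and our moment bounds and cost estimates use (1.2). We also do not treat conditioning on a single height, for which the tilt would vary in space and time.

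## 3. Proof of the main result

Part (a) is contained in Theorem 1.3. Choose $\lambda$ with $v(\lambda)=v$. The bounds (1.4) and (1.5) pass to $\mathsf h$, so all moments of $F_\ell$ are bounded.

**Claim.** $\limsup_\ell\operatorname{Var}F_\ell\le\sigma_f^2$.

*Proof of Claim.* Choose $T(\ell)$ so that Theorem 1.5 applies and the variances of $F_\ell$ under $\mu$ and under $\mathsf h$ differ by $o(1)$. Let $G$ be $F_\ell$ truncated at $\pm n$ and then centered. For $0<\theta\le1/(4n)$, the measure $\nu=(1+\theta G)\mu$ satisfies
$$\nu\le2\mu,\qquad\mathbb E_\nu F_\ell=\theta\,\mathbb E[F_\ell G],\qquad\operatorname{Ent}(\nu\mid\mu)\le\tfrac12\theta^2\,\mathbb EG^2+C\theta^3n^3 .$$
Apply Theorem 1.5, then let $\theta\to0$ and $n\to\infty$. By uniform integrability, $s=\limsup\operatorname{Var}F_\ell$ satisfies $s^2\le\sigma_f^2s$. This proves the claim.

Take $M_\ell$ from Proposition 1.4(ii). The case $G(x)=x$ and the Claim give
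$$\limsup\mathbb E(F_\ell-M_\ell)^2\le\sigma_f^2-2\int f\cdot\nabla\varphi+\int\nabla\varphi\cdot a\nabla\varphi+\eta .$$
Along a maximizing sequence in (1.3), with $\eta\to0$, the right side tends to $0$ and $\int f\cdot\nabla\varphi\to\sigma_f^2$. Hence
$$\mathbb E[F_\ell\,G(F_\ell)]-\sigma_f^2\,\mathbb EG'(F_\ell)\to0 .$$
Taking $G(x)=e^{i\theta x}$ shows that every subsequential limit of $F_\ell$ is $N(0,\sigma_f^2)$. The moments converge because they are bounded. This proves (b).

For the upper bounds in (c), apply (1.5) to a unit flow from $0$ to $z$. Its energy can be taken to be $O(\log|z|)$ if $D=2$, and $O(1)$ if $D\ge3$. For the lower bound when $D=2$, choose a finitely supported $\psi$ with $\psi(z)-\psi(0)=1$ and $\sum|\nabla\psi|^2\le C/\log|z|$. By (1.6),
$$\operatorname{Cov}(\mathsf h(z)-\mathsf h(0),S_\psi)=1,\qquad \mathbb ES_\psi^2\le C/\log|z| .$$
The Cauchy–Schwarz inequality finishes the proof. ∎

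## 4. The tilted measure

### 4.1. Convexity

Write $\mathcal D\psi(z)=\psi(z+e_0)-P\psi(z)$. By (1.2), $P\psi(z)$ is an average of $\psi$ over $z$ and its spatial neighbors, with all weights at least $\kappa^{-1}$. We call these points, together with $z+e_0$, the *stencil* of $z$. Put $B(u,\delta)=H(u+\delta)-H(u)-DH(u)\cdot\delta$. Then
$$c|\delta|^2(1+|u|+|u+\delta|)^{-\beta}\le B(u,\delta)\le C|\delta|^2.\tag{4.1}$$

The derivative $\psi$ of $h$ in a noise direction $\xi$ solves $\mathcal D\psi=\xi$. Therefore
$$\sum_z\rho(z)\mathcal D\psi(z)=\lambda\sum_x\psi(x,T)\qquad\text{whenever }\psi(\cdot,0)=0.\tag{4.2}$$
Equivalently, $\rho(\cdot,T-1)=\lambda$, and $\rho$ evolves backward in time by the transpose of $P$. It follows that $\sum_x\rho(x,t)=\lambda L^d$, that $\mathbb E\rho=\lambda$, and that
$$\rho(x,t)\ge\kappa^{-s}\rho(y,t+s)>0\qquad\text{if }|x-y|_1\le s.\tag{4.3}$$

Differentiating (1.1) twice and using (4.2) gives
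$$\lambda D^2Y[\xi,\xi]=\sum_z\rho\,D^2H(\nabla'h)[\nabla'\psi,\nabla'\psi]\ge0.\tag{4.4}$$
So $\mu$ has density $e^{-U(\omega)}$ with $D^2U\ge I$. Two standard facts follow [BL, BGL]. First, $\sum\xi(\omega-\mathbb E\omega)$ is subgaussian with variance proxy $\sum\xi^2$. Second, $\operatorname{Var}G\le\mathbb E\langle DG,(D^2U)^{-1}DG\rangle$. By (4.4), $D^2U[\xi,\xi]\ge\sum_z|\nabla\psi(z)|^2/K(z)$, where $K=C(1+1/\rho)(1+|\nabla'h|)^\beta$. For a function $G$ of the increments we therefore have
$$\operatorname{Var}G\le\mathbb E\sum_zK(z)\Big|\frac{\partial G}{\partial(\nabla h(z))}\Big|^2.\tag{4.5}$$

Integration by parts in $\omega$ gives
$$\mathbb E[G\,(\omega(z)+\rho(z))]=\mathbb E\,\frac{\partial G}{\partial\omega(z)}.\tag{4.6}$$
In particular $\mathbb E\omega(z)=-\lambda$, and the conditional mean of $\omega(x,t)$ given the heights up to time $t$ is $-\bar\rho(x,t)$.

The map $\omega\mapsto h$ is triangular with unit Jacobian. So $h$ has density proportional to $e^{-\mathcal A}$, where $\mathcal A=\frac12\sum_z(\nabla_{e_0}h-H(\nabla'h))^2+\lambda Y$. For $\psi$ vanishing at the times $0$ and $T$,
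$$\partial_\psi\mathcal A=S_\psi,\qquad\partial_\psi^2\mathcal A=\sum_z\big((\mathcal D\psi)^2-\omega\,D^2H(\nabla'h)[\nabla'\psi,\nabla'\psi]\big).\tag{4.7}$$
Integration by parts in $h$ now gives (1.6). The same identities hold conditionally on the heights up to any time before the support of $\psi$.

**Lemma 4.1.** *There is a constant $C_0$ with the following properties.*

(a) *If $\xi$ is supported on one time level, then $\lambda D^2Y[\xi,\xi]\le C_0\sum\rho\,\xi^2$.*

(b) *If $0\le\xi\le\theta$ and $\xi$ is supported on $R$ consecutive time levels, then $\lambda\big(Y(\omega+\xi)-Y(\omega)\big)\le e^{C_0\theta R}\sum\rho\,\xi$.*

*Proof.* We first show that, for large $C_0$ and all $\psi$,
$$\psi+H(\nabla'h+\nabla'\psi)-H(\nabla'h)\le C_0^{-1}\log Pe^{C_0\psi}.$$
Let $m$ and $o$ be the maximum and the oscillation of $\psi$ over a point and its spatial neighbors. The left side is an average of $\psi$ with weights at least $\kappa^{-1}$, so it is at most $m-o/\kappa$. The right side is at least $m-C_0^{-1}\log\kappa$. This settles the case $C_0o\ge\kappa\log\kappa$. In the other case the left side is at most $P\psi+Co^2$, and the right side is at least $P\psi+cC_0o^2$.

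Now let $\psi=h(\omega+\xi)-h(\omega)$ and $\chi=e^{C_0\psi}$. We have shown that $\chi(z+e_0)\le e^{C_0\xi(z)}P\chi(z)$. Since $C_0\psi\le\chi-1$, applying (4.2) to $\chi-1$ gives
$$\lambda\big(Y(\omega+\xi)-Y(\omega)\big)\le C_0^{-1}\sum\rho\,(e^{C_0\xi}-1)P\chi .$$
In case (a), $P\chi=1$ on the support of $\xi$, and we expand to second order. In case (b), $P\chi\le e^{C_0\theta(R-1)}$ there. ∎

### 4.2. Proof of Proposition 1.2

*Positive moments of $\rho$.* Lemma 4.1(a) gives $\partial\rho(z)/\partial\omega(z)\le C_0\rho(z)$. So (4.6) with $G=\rho(z)^m$ yields
$$\mathbb E\rho^{m+1}\le\mathbb E[\rho^m|\omega|]+C_0m\,\mathbb E\rho^m .$$
Hölder's inequality bounds all moments of $\rho$.

*Negative moments of $\rho$.* Let $M$ be a large constant, let $R\ge1$ be an integer, and let $E=\{\rho(x,t)\le e^{-MR}\}$. If $t+2R>T-1$, then $E$ is empty by (4.3). Otherwise put
$$Q=\{(y,s):|y-x|_1\le R,\ t+R\le s<t+2R\},\qquad\xi=\tfrac\lambda2\mathbf 1_Q .$$
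On $E$ we have $\rho\le\kappa^{2R}e^{-MR}$ throughout $Q$. By Lemma 4.1(b), adding $\xi$ to the noise then raises $\lambda Y$ by at most $1$.

If in addition $\sum_Q\omega\le-\lambda|Q|/2$, adding $\xi$ multiplies the density of $\mu$ by at least $e^{\lambda^2|Q|/8-1}$. That part of $E$ therefore has probability at most $e^{1-\lambda^2|Q|/8}$. The rest has probability at most $e^{-\lambda^2|Q|/8}$, by the subgaussian bound. Thus $\mu(E)\le4e^{-cR^D}$. Since $D\ge2$, all negative moments are bounded.

*Gradients.* Let $N_p=\max_{e\in\mathcal E}\|\nabla_eh(z)\|_p$, which is finite for each $T$. Spatial translation invariance gives $\mathbb E\nabla_eh=0$ for $e\in\mathcal E$. Apply (4.5) to $\nabla_eh(z)$ and to $|\nabla_eh(z)|^p$. Hölder's inequality gives
$$N_2^2\le C(1+N_2)^\beta,\qquad N_{2p}^{2p}\le N_p^{2p}+C(1+N_{2p})^{2p-2+\beta}.$$
Since $\beta<2$, every $N_p$ is bounded. Equation (1.1) then bounds $\nabla_{e_0}h$. This proves (1.4).

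*Linear statistics.* Let $F$ be the sum in (1.5). Applying (4.5) to $F$ and to $|F|^p$ gives $\mathbb EF^2\le C\sum|b|^2$ and
$$\mathbb E|F|^{2p}\le(\mathbb E|F|^p)^2+p^2\,\mathbb E\Big[|F|^{2p-2}\sum K|b|^2\Big].$$
All moments of $K$ are bounded, so (1.5) follows by induction. ∎

### 4.3. Föllmer's coupling

Let $W_x$ be independent Brownian motions in a filtration $(\mathcal F_s)$. An adapted drift $\alpha$ defines a noise
$$\omega(x,t)=W_x(t+1)-W_x(t)+\int_t^{t+1}\alpha_x(s)\,ds .$$
We use the following fact [Fö, Le]. If this noise has law $\nu$, then $\operatorname{Ent}(\nu\mid\mathbb P)\le\frac12\mathbb E\sum_x\int\alpha_x^2$. For every $\nu$ of finite entropy, equality is attained on some filtered space by the Föllmer drift, which is the logarithmic gradient of the conditional expectation of $d\nu/d\mathbb P$.

For $\nu=\mu$, this drift is a bounded Lipschitz function of the path, because $Y$ has bounded first and second derivatives. So $\mu$ can be realized as a strong solution driven by any given $W$. In this realization,
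$$\alpha_x(s)=-\mathbb E[\rho(x,\lfloor s\rfloor)\mid\mathcal F_s].\tag{4.8}$$
Given $\mathcal F_t$, the future has the $\mu$-conditional law given $h(\cdot,t)$.

A *perturbation* is a square integrable adapted process $w$. Let $h'$ be the height produced by the drift $\alpha+w$, and call $\psi=h'-h$ the *displacement*. Define the *cost* at $z=(x,t)$ by
$$\mathsf c(z)=\frac12\int_t^{t+1}w_x(s)^2\,ds+\bar\rho(z)\,B(\nabla'h(z),\nabla'\psi(z))\ge0 .$$

**Lemma 4.2.** (a) *Suppose $w$ vanishes before an integer time $t_0$. Given $\mathcal F_{t_0}$, the relative entropy of the law of $h'$ with respect to that of $h$ is at most $\mathbb E[\sum_z\mathsf c(z)\mid\mathcal F_{t_0}]$.*

(b) *If $d\nu/d\mu$ is bounded, then on some filtered space there is a perturbation with $h'\sim\nu$ and $\sum_z\mathbb E\mathsf c(z)=\operatorname{Ent}(\nu\mid\mu)$.*

*Proof.* If $h'\sim\nu$, then
$$\operatorname{Ent}(\nu\mid\mu)=\operatorname{Ent}(\nu\mid\mathbb P)-\operatorname{Ent}(\mu\mid\mathbb P)+\lambda\,\mathbb E\sum_x\psi(x,T).$$
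The difference of entropies is at most $\mathbb E\sum_x\int(\frac12w_x^2+\alpha_xw_x)$. Equality holds when $\alpha+w$ is the Föllmer drift of $\nu$.

The displacement satisfies $\mathcal D\psi(z)=\int_t^{t+1}w_x+B(\nabla'h,\nabla'\psi)$. By (4.2) and (4.8), the last term above equals $-\mathbb E\sum_x\int\alpha_xw_x+\mathbb E\sum\bar\rho B$. Adding the two contributions proves (b). The same computation, conditioned on $\mathcal F_{t_0}$, proves (a). ∎

By (4.1) and the equation for $\psi$,
$$|\nabla\psi(z)|^2\le K'(z)\,\mathsf c(z),\qquad K'=C(1+1/\bar\rho)(1+|\nabla'h|+|\nabla'h'|)^\beta .\tag{4.9}$$

### 4.4. Proof of Theorem 1.3

Take two-sided Brownian motions $W_x$, $x\in\mathbb Z^d$. Identify $\Gamma$ with a box in $\mathbb Z^D$. For $y\in\Gamma$, realize $\mu_{T,\lambda}$ from the Brownian increments in $\Gamma-y$, so that $y$ sits at the origin. Write $X=(\nabla h,\bar\rho)$. Primes in the next claim refer to a second such system, with parameters $T',\lambda',y'$.

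**Claim.** If the cube $Q$ of side $R$ centered at the origin lies in the interior of both systems, then
$$\frac1{|Q|}\sum_{z\in Q/2}\mathbb E|X(z)-X'(z)|\le C\big(R^{-1/2}+|\lambda-\lambda'|\big)^{1/2}.$$

*Proof of Claim.* Let $\Delta=h-h'$, $u=\nabla'h$ and $u'=\nabla'h'$. Put $B_1=B(u,u'-u)$ and $B_2=B(u',u-u')$. Then
$$\mathcal D\Delta=\omega-\omega'-B_1,\qquad\mathcal D'\Delta=\omega-\omega'+B_2 .$$
Let $\eta$ be a cutoff supported in $Q$, equal to $1$ on $Q/2$, with $|\nabla\eta|\le C/R$. Put $\tilde\Delta(x,t)=\Delta(x,t)-\Delta(0,t)$. Apply (4.2) to $\eta\tilde\Delta$ in both systems and subtract:
$$\sum\eta\big[-(\rho-\rho')(\omega-\omega')+\rho B_1+\rho'B_2\big]=-\sum\eta\,(\rho-\rho')\nabla_{e_0}\Delta(0,t)+O(R^{-1})\sum_Q(\rho+\rho')\max|\tilde\Delta| .$$
The maximum is over the stencil.

The two systems share $W$, so $\omega-\omega'=\int(\alpha-\alpha')$. By (4.8),
$$-\mathbb E[(\rho-\rho')(\omega-\omega')]=\mathbb E\int_t^{t+1}(\alpha_x-\alpha'_x)^2\ge\mathbb E(\bar\rho-\bar\rho')^2+0 .$$
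The inequality holds because $\alpha_x-\alpha_x'$ is a martingale on $[t,t+1)$.

By (1.5), $\|\tilde\Delta\|_2\le CR^{1/2}$ on $Q$. For $\xi$ supported on one time level, (4.6) and Lemma 4.1(a) give $\|\sum\xi(\omega+\rho)\|_2^2\le C\sum\xi^2$. Together with the subgaussian bound, this gives $\|\sum\xi(\rho-\lambda)\|_2^2\le C\sum\xi^2$. Hence the right side of the identity has expectation at most $C|Q|(R^{-1/2}+|\lambda-\lambda'|)$.

Finally, (4.1), (1.4) and Cauchy–Schwarz give $\mathbb E|u-u'|\le C(\mathbb E\rho B_1)^{1/2}$. Also $|\nabla_{e_0}\Delta|\le C|u-u'|+\int|\alpha-\alpha'|$. This proves the claim.

Average the Claim over independent uniform $y$ and $y'$. Moving both by $z\in Q$ amounts to shifting the Brownian motions, and changes the law of $(y,y')$ by $O(R/\min(T,T'))$. Therefore
$$\operatorname*{avg}_{y,y'}\|X(0)-X'(0)\|_1\le C\big(R^{-1/2}+|\lambda-\lambda'|\big)^{1/2}+\frac{CR}{\min(T,T')}.$$
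So $\operatorname{avg}_yX(0)$ is Cauchy in $L^1$. Its limit $X^\lambda$ satisfies $\operatorname{avg}_y\|X(0)-X^\lambda\|_1\to0$ and depends continuously on $\lambda$.

The space-time shifts of $X^\lambda$ define the limiting field. It is mixing because it is a factor of independent Brownian increments. A diagonal argument provides the points $y_T$.

*The velocity.* We have $v(\lambda)=\lim\mathbb E_\mu Y/V$, and $v(\lambda)$ is continuous. Since $\sum\rho=\lambda V$, (4.6) gives $\operatorname{Cov}(Y,\sum\omega)=V$. Also $\operatorname{Var}\sum\omega\le V$. Hence
$$\partial_\lambda\mathbb E_\mu Y=-\operatorname{Var}Y\le-V,$$
so $v(\lambda)+\lambda$ is nonincreasing.

Fix $n$, and let $m_n=\mathbb Eh(0,n)$ for the untilted model. The sum $\sum_xh(x,t+n)$ is a convex function of $h(\cdot,t)$ and the next $n$ levels of noise. Bound it below by its tangent plane at the point where $h(\cdot,t)=0$ and the noise equals the increments of $W$. The coefficients of this plane lie in $[0,(2d+1)^n]$. Those multiplying $h(\cdot,t)$ have mean $1$ and are independent of $\mathcal F_t$. Since $\alpha\le0$ and $\mathbb E\alpha=-\lambda$,
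$$\mathbb E_\mu h(0,t+n)\ge\mathbb E_\mu h(0,t)+m_n-n(2d+1)^n\lambda .$$
At $\lambda=0$ this shows that $m_n$ is superadditive, so $v_0$ exists. It is finite because (1.2) bounds $h(0,n)$ by $Cn$ plus the maximal sum of the noise along a path. For $\lambda>0$ the inequality gives $v(0+)\ge m_n/n$ for every $n$. Since $v(\lambda)\le v_0$, we conclude that $v(0+)=v_0$.

*The conditioning.* Let $A=\{Y\le vV\}$ with $v=v(\lambda)$, and take $\lambda'>\lambda$. By (1.5), $Y/V\to v(\lambda')<v$ in $\mu_{T,\lambda'}$-probability. Hence
$$\lambda'v(\lambda')-o(1)\le V^{-1}\log\mathbb E_{\mu_{T,\lambda'}}[e^{\lambda'Y}\mathbf 1_A]\le\lambda'v .$$
Also $V^{-1}\log\mathbb Ee^{-\lambda'Y}\to-\int_0^{\lambda'}v(s)\,ds$. Letting $\lambda'\downarrow\lambda$ gives
$$V^{-1}\log\mathbb P(A)\to-\int_0^\lambda(v(s)-v)\,ds<0 .$$

The same bounds give $V^{-1}\operatorname{Ent}(\mathbb P(\cdot\mid A)\mid\mu_{T,\lambda'})\le\lambda'(v-v(\lambda'))+o(1)$. Couple these two measures by Lemma 4.2(b). The expected cost at a uniform point tends to $0$ as $T\to\infty$ and then $\lambda'\downarrow\lambda$. The variables $1/\bar\rho$ and $\nabla'h$ are tight, and $B(u,\delta)\ge c(u)\min(|\delta|^2,|\delta|)$ with $c(u)>0$ locally uniformly. So $\nabla\psi$ at a uniform point tends to $0$ in probability. Continuity of $X^\lambda$ completes the proof. ∎

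### 4.5. Proof of Proposition 1.4

Given $\mathcal G_Q$, the heights in $Q$ have density proportional to $\exp(-\frac12\sum\omega(z)^2)$, the sum being over the stencils that meet $Q$. This density depends continuously on the increments within distance $2$ of $Q$, and does not depend on $T$. By Proposition 1.2, both this description and (1.6) pass to $\mathsf h$. In particular, $g_Q$ is a continuous local function with all moments finite.

Partition $\mathbb Z^D$ into cells of side $n+2$, each containing a concentric cube $Q_i$ of side $n$. Write $g_i=g_{Q_i}(\zeta)$. For $j\ne i$, $g_j$ is $\mathcal G_{Q_i}$-measurable, so the $g_i$ are orthogonal. If $Q_i\subset Q$, then $g_i=g_Q-\mathbb E[g_Q\mid\mathcal G_{Q_i}]$. Consequently
$$\mathbb E\Big(g_Q-\sum_{Q_i\subset Q}g_i\Big)^2=\mathbb Eg_Q^2-\sum_{Q_i\subset Q}\mathbb Eg_i^2 .\tag{4.10}$$
Moreover $\mathbb Eg_Q^2\le C|\zeta|^2|Q|$, by (1.6) applied to a cutoff of $\zeta\cdot z$. It follows that $\mathbb Eg_Q^2/|Q|$ converges to a quadratic form $b(\zeta)$. We define
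$$\zeta\cdot a\zeta=\mathbb Eq_\zeta-b(\zeta).$$

(i) The left side of (4.10), divided by $|Q|$, tends to $0$ as $Q$ grows and then $n\to\infty$. Orthogonality also holds conditionally on $\mathcal G_Q$, so
$$\mathbb E\big[(\textstyle\sum g_i)^2\mid\mathcal G_Q\big]=\mathbb E\big[\sum g_i^2\mid\mathcal G_Q\big].$$
Apply the $L^1$ ergodic theorem to $\sum g_i^2$ and to $\sum q_\zeta$. This gives (i).

(ii) Put $\varepsilon=\ell^{-D/2}$ and $\psi(z)=\varepsilon\ell\,\varphi(z/\ell)$. Let $z_i$ be a corner of the $i$th cell, and define
$$M_\ell=S_\psi-\sum_ig_{Q_i}\big(\varepsilon\nabla\varphi(z_i/\ell)\big).$$
Near $Q_i$, the gradient of $\psi$ is constant up to $O(\varepsilon/\ell)$. So the covariance of $S_\psi$ with the $i$th term equals the variance of that term, up to $O(\varepsilon^2/\ell)$. By orthogonality and (1.6),
$$\mathbb EM_\ell^2\to\int\Big(\mathbb Eq_\zeta-\frac{\mathbb Eg_{Q_1}(\zeta)^2}{(n+2)^D}\Big)\Big|_{\zeta=\nabla\varphi(y)}dy .$$
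For large $n$ this is at most $\int\nabla\varphi\cdot a\nabla\varphi+\eta$.

Summation by parts writes $F_\ell$ as a linear function of the heights with coefficients $O(\varepsilon/\ell)$. Let $\tilde F_\ell$ be obtained by replacing every height in the $i$th cell by $\mathsf h(z_i)$, and centering. By (1.5), $\|F_\ell-\tilde F_\ell\|_2=O(1/\ell)$. The variable $\tilde F_\ell$ is measurable with respect to every $\mathcal G_{Q_i}$. Hence
$$\mathbb E[M_\ell G(\tilde F_\ell)]=\mathbb E[S_\psi G(\tilde F_\ell)]=(\partial_\psi\tilde F_\ell)\,\mathbb EG'(\tilde F_\ell).$$
Since $\partial_\psi\tilde F_\ell\to\int f\cdot\nabla\varphi$, this proves (ii).

Finally, take $f=\nabla\varphi$ and $G(x)=x$ in (ii). Cauchy–Schwarz and (1.5) give $\int|\nabla\varphi|^2\le C\int\nabla\varphi\cdot a\nabla\varphi$ for all $\varphi$. Hence $a$ is positive definite. ∎

## 5. Proof of Theorem 1.5

Put $\varepsilon=\ell^{-D/2}$. We use three laws of large numbers on cubes of side at least $\sqrt\ell$ within distance $\ell^2$ of the origin:

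- Proposition 1.4(i);
- the ergodic theorem for $\bar\rho$;
- the ergodic theorem for $(1+1/\bar\rho)(1+|\nabla'h|)^\beta$.

For fixed $\ell$, these involve finitely many continuous local observables with bounded moments. So if $T(\ell)$ grows fast enough, they hold in $L^1$ under $\mu$, uniformly over such cubes.

Couple $\nu_\ell$ and $\mu$ by Lemma 4.2(b). Then
$$\sum_z\mathbb E\mathsf c(z)=\operatorname{Ent}(\nu_\ell\mid\mu)\le\log2 .$$
Because $\nu_\ell\le2\mu$, the field $h'$ also obeys the bounds on $\nabla h$ in Proposition 1.2, with the same centering. We pass to subsequences freely.

### 5.1. Compactness of the displacement

For a bounded open set $U\subset\mathbb R^D$, write
$$[\![X]\!]_p=\Big(\ell^{-D}\sum_{z\in\ell U}\mathbb E|X(z)|^p\Big)^{1/p}.$$
All moments of $K'$ are bounded. So (4.9) and Hölder's inequality give
$$[\![\nabla\psi]\!]_q\le C_q\,\varepsilon\qquad(q<2).\tag{5.1}$$
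We also need a bound above the exponent $2$. This is where the fluctuation bounds for $h$ and $h'$ enter.

**Lemma 5.1.** *Let $1\le r\le C\ell$, and let $k$ be a kernel supported within distance $Cr$ of the origin with $|k|\le Cr^{-D}$. Then $\|k*\nabla\psi(z)\|_p\le C_p\,\varepsilon(\ell/r)^{D/2}$ for all $p$. For some $p>2$,*
$$[\![k*\nabla\psi]\!]_p\le C\varepsilon(\ell/r)^{1/4}.$$

*Proof.* Apply (1.5) to $k*\nabla h$ and to $k*\nabla h'$, and subtract. This gives the first bound, since $r^{-D/2}=\varepsilon(\ell/r)^{D/2}$. By (5.1), $[\![k*\nabla\psi]\!]_q\le C\varepsilon$ for $q<2$. Interpolate between this bound and the first bound with exponent $4$, taking $q$ and $p$ close to $2$. ∎

Interpolate $(\varepsilon\ell)^{-1}\psi(\ell\,\cdot)$ multilinearly, and subtract its mean over the unit cube. By (5.1), these fields are tight in $W^{1,q}_{\rm loc}$ with the weak topology. Let $\Psi$ be a limit in law. Averages of $\nabla\psi/\varepsilon$ over cubes of side comparable to $\ell$ converge with all moments, by Lemma 5.1. Also
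$$\mathbb E_{\nu_\ell}F_\ell\to\mathbb E\int f\cdot\nabla\Psi .\tag{5.2}$$

On such a cube, (4.9) gives $(\operatorname{avg}|\nabla\psi|)^2\le(\operatorname{avg}K')(\operatorname{avg}\mathsf c)$. By (5.1) and the ergodic theorem, $\operatorname{avg}K'$ converges in probability to a constant. Apply Fatou's lemma, sum over the cubes of a partition, and refine the partition. This gives
$$\mathbb E\int_{\mathbb R^D}|\nabla\Psi|^2<\infty .$$

We will prove that
$$\liminf_\ell\sum_z\mathbb E\mathsf c(z)\ge\frac12\,\mathbb E\int\nabla\Psi\cdot a\nabla\Psi .\tag{5.3}$$
By (1.3), $|\int f\cdot\nabla\Psi|^2\le\sigma_f^2\int\nabla\Psi\cdot a\nabla\Psi$. So (5.2) and (5.3) imply Theorem 1.5.

### 5.2. The cost of one cube

Fix $\delta\in(0,1)$. Let $Q\subset\ell U$ be a cube with center $z_Q$ and side $R=\lfloor\delta\ell\rfloor$. Let $t_Q$ be the last time before the concentric cube $3Q$. Take a cutoff $\eta_Q$ equal to $1$ on $2Q$ and to $0$ off $3Q$, with $|\nabla\eta_Q|\le C/R$. For $\zeta\in\mathbb R^D$, put
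$$\psi_\zeta(z)=\varepsilon\,\eta_Q(z)\,\zeta\cdot(z-z_Q).$$

**Lemma 5.2.** *Let $\zeta$ be $\mathcal F_{t_Q}$-measurable with values in a fixed finite set $\mathcal Z$. Let $w^\circ$ be a perturbation with displacement $\psi^\circ$ and cost $\mathsf c^\circ$. Suppose that for each $z=(x,t)\notin Q$, we have $\psi^\circ=\psi_\zeta$ on the stencil of $z$, and $w^\circ_x$ is constant on $[t,t+1)$. Then, as $\ell\to\infty$,*
$$\sum_{z\in Q}\mathbb E\mathsf c^\circ(z)\ge\frac{\delta^D}2\,\mathbb E[\zeta\cdot a\zeta]-C_{\mathcal Z}\,\delta^{5D/4}-o(1).$$

*Proof.* Fix a value $\zeta\in\mathcal Z$, and let $A\in\mathcal F_{t_Q}$ be the event that it occurs. Put $m=\delta^D$ and $S=S_{\psi_\zeta}$. The law of $h+\psi_\zeta$ has density $G=\exp(\mathcal A(h)-\mathcal A(h-\psi_\zeta))$ with respect to $\mu$.

By (4.7) and Taylor's formula, $\|\log G-S\|_1\le Cm$. The variable $G-1-S$ has mean zero and is at least $\log G-S$. Hence
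$$\|G-1-S\|_1\le Cm .$$
Also $\mathbb ES^4=3\,\mathbb E[S^2\partial^2_{\psi_\zeta}\mathcal A]$, so $\|S\|_4\le C\sqrt m$.

Let $\bar G$ and $\bar S$ be the conditional expectations of $G$ and $S$ given the heights outside $Q$. Put $\phi(x)=x\log x-x+1$. On $A$, the fields $h+\psi^\circ$ and $h+\psi_\zeta$ agree outside $Q$. Relative entropy decreases when we pass to a marginal. So Lemma 4.2(a) gives
$$\mathbb E\Big[\mathbf 1_A\sum_z\mathsf c^\circ(z)\Big]\ge\mathbb E[\mathbf 1_A\,\phi(\bar G)].$$

Use the inequality $\phi(1+x)\ge xy-(e^y-1-y)$ with $y=\bar S\,\mathbf 1\{|\bar S|\le m^{1/4}\}$. It gives
$$\tfrac12\bar S^2-\phi(\bar G)\le\tfrac12\bar S^2\mathbf 1\{|\bar S|>m^{1/4}\}+m^{1/4}|\bar G-1-\bar S|+Cm^{1/4}\bar S^2 .$$
The right side has expectation at most $Cm^{5/4}$.

Next, $S-\bar S=\varepsilon\,g_Q(\zeta)$. The conditional form of (1.6) therefore gives
$$\mathbb E[\mathbf 1_A\bar S^2]=\mathbb E\Big[\mathbf 1_A\Big(\sum_zq_{\psi_\zeta}(z)-\varepsilon^2\,\mathbb E[g_Q(\zeta)^2\mid\mathcal G_Q]\Big)\Big].$$

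For $z\notin Q$, on $A$, we have $\mathsf c^\circ=\frac12(\mathcal D\psi_\zeta-B)^2+\bar\rho B$ with $B=B(\nabla'h,\nabla'\psi_\zeta)$. Since $|\nabla\psi_\zeta|\le C\varepsilon$, this equals $\frac12q_{\psi_\zeta}(z)+o(\varepsilon^2)$ in $L^1$, uniformly in $z$. There are $O(\ell^D)$ such nonzero terms. Subtracting them leaves
$$\mathbb E\Big[\mathbf 1_A\sum_{z\in Q}\mathsf c^\circ\Big]\ge\frac{\varepsilon^2}2\,\mathbb E\Big[\mathbf 1_A\Big(\sum_{z\in Q}q_\zeta(z)-\mathbb E[g_Q(\zeta)^2\mid\mathcal G_Q]\Big)\Big]-Cm^{5/4}-o(1).$$
Apply Proposition 1.4(i) and sum over $\mathcal Z$. ∎

### 5.3. Gluing

It remains to modify $\psi$ near the boundary of each cube, at small cost, so that Lemma 5.2 applies. Fix $\gamma\in(0,\frac12)$ and $M\ge1$. Tile space-time by cubes of side $R=\lfloor\delta\ell\rfloor$, with a uniform random offset. The offset is $\mathcal F_0$-measurable and independent of everything else, and expectations include it. Sums over $Q$ run over the tiles contained in $\ell U$. Let $Q^-=(1-\gamma)Q$.

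*The affine function.* Let $\tilde\zeta_Q$ be the average forward gradient of $\psi/\varepsilon$ over the earlier cube $Q-3Re_0$. Obtain $\zeta_Q$ by rounding each coordinate toward zero in $M^{-1}\mathbb Z$, and set $\zeta_Q=0$ if $|\tilde\zeta_Q|>M$. Then $|\zeta_Q|\le|\tilde\zeta_Q|$ and $|\zeta_Q-\tilde\zeta_Q|\le e_M(\tilde\zeta_Q)$, where
$$e_M(\zeta)=C/M+|\zeta|\min\big(1,(|\zeta|-M+1)_+\big).$$
Let $l_Q$ be the affine function with slope $\varepsilon\zeta_Q$ and the same mean as $\psi$ on $Q-3Re_0$. It is $\mathcal F_{t_Q}$-measurable.

*The modified displacement.* Put $\psi_1=\psi$. For $r=2,4,\dots$, let $\psi_r(z)$ be the average of $\psi$ over $z-\{1,\dots,r\}^D$, and let $\Delta_r=\psi_r-\psi_{2r}$. Both $\Delta_r/r$ and $\nabla\Delta_r$ are convolutions of $\nabla\psi$ with kernels as in Lemma 5.1.

Let $r_*$ be the largest power of $2$ below $\tau\ell$, where $\tau\ll\gamma\delta$. Choose cutoffs $\chi_r$ equal to $1$ on $Q^-$ and to $0$ at distance $r$ or more from $Q^-$, with $|\nabla\chi_r|\le C/r$. In particular $\chi_1=\mathbf 1_{Q^-}$. Choose $\chi$ equal to $1$ on $(1-\frac\gamma2)Q$ and to $0$ off $(1-\frac\gamma4)Q$, with $|\nabla\chi|\le C/(\gamma R)$. Define
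$$\psi^\circ=\psi_{\zeta_Q}+\chi\,(\psi_{r_*}-l_Q)+\sum_{r<r_*}\chi_r\Delta_r .$$
On $Q^-$, the sum telescopes and $\psi^\circ-\psi$ is constant. Near and beyond the boundary of $Q$, we have $\psi^\circ=\psi_{\zeta_Q}$.

For $z=(x,t)$, the variable $\psi^\circ(z+e_0)-\chi_1(z+e_0)\int_t^{t+1}w_x$ is $\mathcal F_t$-measurable. Hence $\psi^\circ$ is the displacement of a perturbation which on $[t,t+1)$ has the form
$$w^\circ_x(s)=\chi_1(z+e_0)\,w_x(s)+b(z),\qquad b(z)\ \ \mathcal F_t\text{-measurable}.$$
This perturbation satisfies the hypotheses of Lemma 5.2. If the stencil of $z$ lies in $Q^-$, then $\mathsf c^\circ(z)=\mathsf c(z)$. Call the other sites of $Q$ the *layer*. On the layer,
$$\mathsf c^\circ(z)\le C\chi_1(z+e_0)\,\mathsf c(z)+C(1+\bar\rho(z))|\nabla\psi^\circ(z)|^2 .\tag{5.4}$$

**Claim.** Put $E_M=\mathbb E\int_Ue_M(\nabla\Psi)^2$. Then
$$\limsup_{\delta\to0}\,\limsup_{\tau\to0}\,\limsup_{\ell\to\infty}\ \mathbb E\sum_Q\sum_{z\in\text{layer}}\mathsf c^\circ(z)\le C\gamma+C\gamma^{-2}E_M .$$

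*Proof of Claim.* A given site lies within distance $r+2$ of some $\partial Q^-$ with probability at most $Cr/R$ over the offset. So the first term of (5.4) contributes $O(1/R)$.

By the same observation, Lemma 5.1 and Hölder's inequality,
$$\mathbb E\sum_Q\sum_{\rm layer}(1+\bar\rho)|\nabla(\chi_r\Delta_r)|^2\le C\,\frac rR\Big(\frac\ell r\Big)^{1/2}\le\frac C\delta\Big(\frac r\ell\Big)^{1/2}.$$
Summing the square roots over dyadic $r<r_*$, these terms contribute at most $C\tau^{1/2}/\delta$ in total. This vanishes as $\tau\to0$.

The remaining part of $\nabla\psi^\circ$ is bounded by a constant times
$$\varepsilon|\zeta_Q|+|\nabla\psi_{r_*}|+\frac{|\psi_{r_*}-l_Q|}{\gamma R}.$$
For fixed $\tau$, divide by $\varepsilon$ and rescale space-time by $\ell$. On each tile the resulting functions have bounded moments, by Lemma 5.1, and are equicontinuous in probability, by (5.1). So the ergodic theorem lets us replace $\bar\rho$ by $\lambda$, and we may pass to the limit $\Psi$. As $\tau\to0$, the mollification of $\Psi$ converges to $\Psi$ in $L^2(\Omega;H^1_{\rm loc})$.

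The layers occupy a fraction $O(\gamma)$ of space-time. Hence the first two terms contribute at most $C\gamma\,\mathbb E\int|\nabla\Psi|^2$. By Poincaré's inequality, the third contributes at most
$$C\gamma^{-2}\,\mathbb E\sum_Q\Big(\int_{7Q}|\nabla\Psi-\tilde\zeta_Q|^2+|Q|\,e_M(\tilde\zeta_Q)^2\Big),$$
where the cubes are now rescaled to have side $\delta$. As $\delta\to0$, the integrals sum to $o(1)$, because translations are continuous in $L^2$. The sum of the last terms tends to $E_M$. This proves the claim.

Now sum Lemma 5.2 over the $O(\delta^{-D})$ tiles. Since $\mathsf c\ge0$,
$$\sum_z\mathbb E\mathsf c(z)\ge\frac12\,\mathbb E\sum_Q\delta^D\,\zeta_Q\cdot a\zeta_Q-C_M\,\delta^{D/4}-\mathbb E\sum_Q\sum_{\rm layer}\mathsf c^\circ-o(1).$$
Let $\ell\to\infty$, then $\tau\to0$, then $\delta\to0$. Taking $U$ to be a cube, we obtain
$$\liminf_\ell\sum_z\mathbb E\mathsf c(z)\ge\frac12\,\mathbb E\int_U\nabla\Psi\cdot a\nabla\Psi-CE_M^{1/2}-C\gamma-C\gamma^{-2}E_M .$$
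By dominated convergence, $E_M\to0$ as $M\to\infty$. Let $M\to\infty$, then $\gamma\to0$, and finally $U\uparrow\mathbb R^D$. This proves (5.3), and with it Theorem 1.5. ∎
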